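\documentclass[11pt]{article}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\frob}[1]{\lVert #1\rVert_F}
\newcommand{\nuc}[1]{\lVert #1\rVert_*}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tX}{\widetilde X}
\newcommand{\tM}{\widetilde M}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}

\title{Exact Matrix Completion without Incoherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

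\begin{document}
\maketitle

\begin{abstract}
A low rank matrix can often be reconstructed from a small random sample of its entries. Efficient algorithms are known to do this when the matrix is incoherent, and their sample complexity is now optimal in the worst case over incoherent matrices. However, a small sample can also determine a highly coherent matrix, and nuclear norm minimization may then need almost every entry.

We give a polynomial time algorithm whose sample complexity is nearly optimal on \emph{every} matrix. Suppose that revealing each entry with probability $p$ determines an integer matrix of rank $r$, with $n$ rows and columns in total, with probability $1/2$. Then our algorithm recovers it exactly at sampling rate $O(p\log n\log^3 2r)$. For square matrices of bounded rank, rate $O(p)$ suffices. These bounds do not depend on the coherence, the condition number or the size of the entries, and the first extends to power law sampling. The algorithm learns row and column scalings along with the matrix, by local search on a log-determinant potential. The analysis rests on a structure theorem for all approximately low rank matrices that vanish on a random set.
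\end{abstract}

\section{Introduction}
In low-rank matrix completion, we see the entries of an unknown rank-$r$ matrix $M\in\R^{n_1\times n_2}$ on a random set $\Omega\subseteq[n_1]\times[n_2]$ and must supply the others. Let $P_\Omega$ be the map that sets all entries outside $\Omega$ to zero, and let $n=n_1+n_2$. The task is to
\begin{equation}\label{eq:prob}
\text{find } X\in\R^{n_1\times n_2}\quad\text{such that}\quad P_\Omega(X)=P_\Omega(M),\quad \rank(X)\le r .
\end{equation}
We say that $\Omega$ \emph{determines} $M$ if $M$ is the only solution. The standard theory makes two assumptions: $\Omega$ is random, and the row and column spaces of $M$ are incoherent. Without the first, the problem is hard under a graph coloring conjecture \cite{HMRW14}. The second is usually justified by matrices such as $e_1e_1^\top$, which no small random sample determines. This leaves open whether incoherence is needed to \emph{find} a matrix that the sample does determine. Earlier work falls mainly into two groups.

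a) The first group gives efficient algorithms for $\mu$-incoherent matrices. For nuclear norm minimization, a long line of work \cite{CR09,CT10,Rec11,Che15,DC20} recently reached $O(\mu rn\log n)$ samples, which is optimal in the worst case \cite{Har26,YCT26}. For non-convex methods, Jain and Netrapalli \cite{JN15} obtained near linear time with a sample size that depends on neither the condition number nor the accuracy. Near optimal dependence on the rank was obtained in \cite{CLY26}. All these bounds are vacuous once a single leverage score is of constant order. Coherent matrices can be handled if the sampling is matched to their leverage scores or is adaptive \cite{CBSW15,KS13}.

b) The second group asks when \eqref{eq:prob} has a unique solution. Here incoherence is unnecessary. Generic matrices are treated in \cite{KTT15,PBN16}. Yan et al.\ \cite{YCT26} prove uniqueness under a condition that involves only the supports of vectors in the row and column spaces. These results do not provide a polynomial time algorithm.

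The closest algorithmic result is due to Kelner, Li, Liu, Sidford and Tian \cite{KLL23}. They complete $99\%$ of the rows and columns of an arbitrary low rank matrix, in almost linear time, from $n^{1+o(1)}r$ samples up to logarithmic factors in the accuracy. To complete the whole matrix they assume incoherence or a quantitative regularity condition.

{\bf Our results}: We show that randomness of the sample is enough. Let $p^*(M)$ be the least sampling probability at which $\Omega$ determines $M$ with probability at least $1/2$. Our algorithm, Stagewise Reweighted Descent (\textbf{St-RD}), recovers every integer matrix $M$ exactly, in polynomial time, at rate $O(\log n\log^3 2r)\cdot p^*(M)$. For square matrices of bounded rank the rate is $O(p^*(M))$. Thus, on each individual matrix, efficient recovery needs scarcely more data than uniqueness does.

Jain and Netrapalli also asked for optimal algorithms under non-uniform sampling, such as the power law model of \cite{MJD09}. We obtain instance optimality up to logarithmic factors for every product distribution with known weights in a polynomial range. As in \cite{JN15}, our sample size does not depend on the precision. Our running time, however, is a large polynomial.

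{\bf Paper Organization}: Section~\ref{sec:results} states the results and the main lemmas. Section~\ref{sec:rd} analyzes the basic procedure, which completes most of a matrix. Section~\ref{sec:stage} applies it in stages to complete all of it. Section~\ref{sec:conc} lists open problems. The lemmas are proved in the appendix.

{\bf Notation}: A \emph{line} of a matrix is a row or a column. $A_i$ is the $i$th row of $A$, $A_{S,T}$ is a submatrix, and $A_{:,T}$ keeps all rows. The spectral, Frobenius, nuclear and maximum entry norms are $\norm{A}$, $\frob A$, $\nuc A$ and $\norm{A}_\infty$. For a subspace $\cV$, its restriction to the coordinates $T$ is $\cV|_T$. Its \emph{leverage scores} are the diagonal entries of the orthogonal projection onto it. We write $\rank_{\cV}(A)=\dim(\row(A)+\cV)-\dim\cV$. The letter $C$ denotes absolute constants that may change from line to line. Our sampling hypotheses force either that $n$ is large or that every entry is observed, so we assume that $n$ exceeds a suitable constant.

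\section{Our Results and Techniques}\label{sec:results}
\subsection{Problem Setup}
\begin{assumption}[\textbf{Finite description}]\label{as:int}
$M$ has rank $r\ge1$ and integer entries of absolute value at most $2^L$. The numbers $r$ and $L$ are given.
\end{assumption}
\begin{assumption}[\textbf{Uniform sampling}]\label{as:unif}
The positions belong to $\Omega$ independently, each with a given probability $p$.
\end{assumption}
Assumption~\ref{as:int} gives a meaning to exact recovery in polynomial time. The parameter $L$ affects only the running time, which we measure in bit operations. Uniqueness in \eqref{eq:prob} always refers to real matrices. Sampling probabilities are taken to be rationals of polynomial length.

The difficulty of an instance is governed by the following quantity.
\begin{definition}
A subspace $\cV\subseteq\R^T$ is \emph{$k$-spread} if $\dim\cV-\dim\cV|_{T\setminus J}\le |J|/k$ for all $J\subseteq T$. A matrix is $k$-spread if its row and column spaces are.
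\end{definition}
The left side is the dimension of the space of vectors in $\cV$ supported on $J$. So subspaces of a $k$-spread space are $k$-spread. A matrix is $k$-spread exactly when deleting any $g$ rows, or any $g$ columns, lowers its rank by at most $g/k$. In particular $kr\le\min(n_1,n_2)$. The largest such $k$ is known in matroid theory as the strength, and up to normalization it is the support parameter of \cite{YCT26}. If all leverage scores are at most $\mu r/\min(n_1,n_2)$, we may take $k=\min(n_1,n_2)/(\mu r)$. Unlike $\mu$, the spread is unchanged when lines are multiplied by nonzero scalars.

\subsection{Main Results}
\begin{theorem}\label{thm:main}
Let Assumptions~\ref{as:int} and~\ref{as:unif} hold, let $M$ be $k$-spread, and let
\[
p\ \ge\ \min\Big\{1,\ \frac{C\log n\,\log^3(2r)}{k}\Big\}.
\]
Then, with probability at least $1-n^{-10}$, Algorithm~\ref{alg:stage} outputs $M$ in time $\poly(n,L)$.
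\end{theorem}
Some amount of spread is necessary for uniqueness. Theorem~\ref{thm:main} therefore implies a statement with no structural hypothesis.
\begin{theorem}\label{thm:inst}
Let $M$ be any matrix satisfying Assumption~\ref{as:int}.
\begin{itemize}
\item[(a)] The conclusion of Theorem~\ref{thm:main} holds for $p\ge\min\{1,\lambda p^*(M)\}$, where $\lambda=C\log n\log^3(2r)$. If $M$ is square, we may take $\lambda=C\min\{r,\log n\}\log^3(2r)$.
\item[(b)] Let $a_i,b_j>0$ be given weights, and put $\bar n=\sum_i\lceil a_i/a_{\min}\rceil+\sum_j\lceil b_j/b_{\min}\rceil$. Suppose that independent sampling with probabilities $\min\{1,a_ib_j\}$ determines $M$ with probability at least $1/2$. Let $\lambda=C\log\bar n\log^3(2r)$. Then from a sample with probabilities $\min\{1,\lambda a_ib_j\}$ we can compute $M$ in time $\poly(\bar n,L)$, with probability at least $1-n^{-10}$.
\end{itemize}
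\end{theorem}
For power law weights, $\bar n=\poly(n)$. Table~\ref{tab:comp} compares Theorem~\ref{thm:main} with earlier guarantees.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|c|}\hline
 & Hypothesis & Samples & Time\\\hline
St-SVP \cite{JN15} & $\mu$-incoherent & $O(\mu^2r^5n\log^3n)$ & near linear in $n$\\\hline
Riemannian descent \cite{CLY26} & $\mu$-incoherent & $O(\mu rn\log n\log n\kappa)$ & near linear in $n$\\\hline
Nuclear norm \cite{Har26,YCT26} & $\mu$-incoherent & $O(\mu rn\log n)$ & polynomial\\\hline
Rank minimization \cite{YCT26} & $k$-spread & $O((n^2/k)\log n)$ & uniqueness only\\\hline
St-RD (this paper) & $k$-spread & $O((n^2/k)\log n\log^32r)$ & polynomial\\\hline
\end{tabular}
\caption{Guarantees for square matrices. Here $\kappa$ is the condition number, and $n^2/k=O(\mu rn)$ for the best $k$. Our $\mu$ is the square of the one in \cite{JN15}.}\label{tab:comp}
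\end{table}

The gap between the two hypotheses can be extreme. Take $n_1=n_2=m$ and $M_{ij}=\sum_{l=1}^r4^{l(i+j)}$. The entries other than $M_{mm}$ sum to at most $\frac79M_{mm}$, so replacing $M_{mm}$ by zero lowers the nuclear norm. Hence nuclear norm minimization succeeds with probability at most $p$. On the other hand, any $r$ rows and any $r$ columns of $M$ are linearly independent. Every rank-$r$ matrix in general position in this sense is $(m/r)$-spread, so St-RD recovers it from $O(nr\log n\log^32r)$ entries.

\subsection{Overview of Techniques}
{\bf Matrices that vanish on the sample}: If $X$ agrees with $M$ on $\Omega$, then $X-M$ vanishes on $\Omega$, and so does every rescaling of its lines. We show that an approximately low rank matrix that vanishes on $\Omega$ is small outside a few lines. Measuring error after deleting lines is an idea from \cite{KLL23}. Our statement holds for all matrices at once, so one sample serves for any number of iterations. It also measures rank modulo a known subspace. The number of lost lines is proportional to this relative rank, however large the subspace is.

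For a subspace $\cW\subseteq\R^{n_2}$ and a positive vector $z$, let $\Pi_z$ be the orthogonal projection onto $\diag(z)\cW$.
\begin{lemma}\label{lem:kernel}
For each $\eps\in(0,1)$ there is a constant $C_\eps$ with the following property. Fix $\cW$ with $\dim\cW\le d$, where $1\le d\le n$. Fix $1\le R\le d/\eps$ and $\rho\ge1/n$. Let $\Omega$ be sampled with probability $q\ge C_\eps\rho\log n\log(2d)$. Then, with probability at least $1-n^{-12}$, the following holds for all $z\in(0,1]^{n_2}$ and all matrices $E$. Suppose that
\begin{itemize}
\item[(i)] at most $32R/\rho$ coordinates of $z$ are below $1$, and $(\Pi_z)_{jj}\le4\rho$ for all $j$;
\item[(ii)] $P_\Omega(E)=0$, and $E(I-\Pi_z)=H+N$ with $\rank H\le40R$ and $\nuc N\le40R$.
\end{itemize}
Then we can delete at most $\eps R/\rho$ lines of $E$ so that the rest has squared Frobenius norm at most $\eps R$.
\end{lemma}

{\bf Learning the scaling}: A spread subspace becomes incoherent after a diagonal scaling. This goes back to Barthe and Forster \cite{Bar98,For02}. Cohen et al.\ \cite{CLM15} showed that leverage scores can be flattened by reweighting few coordinates, and Wang et al.\ \cite{WZZ14} proposed estimating such weights for coherent matrix completion. The obstacle is that the right scaling depends on the unknown matrix. We search for the scaling and the completion together, using a potential built from the log-determinant surrogate for rank \cite{FHB03}. Lemma~\ref{lem:kernel} shows that the search never stalls, and the potential can keep falling only if most entries become exponentially accurate.

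{\bf Proceeding in stages}: One search loses some lines, and we do not always know which. If $M$ is spread, those lines carry only a fraction of the missing rank. We therefore repeat the search modulo what has been learned, halving the missing rank each time. This needs three elementary facts about \emph{known} subspaces.
\begin{lemma}\label{lem:spread}
Let $\cV\subseteq\R^T$, $|T|\le n$, be spanned by given integer vectors with entries bounded by $2^L$. Let $k_0\le n$ be a positive integer.
\begin{itemize}
\item[(i)] If $\cV$ is $k_0$-spread, we can find in polynomial time a diagonal $D$ such that $D\cV$ has leverage scores at most $2/k_0$. Its diagonal entries are powers of two in $[2^{-\poly(n,L)},1]$.
\item[(ii)] If $\cV$ is $k_0$-spread and each coordinate is kept independently with probability $q$, then restriction to the kept coordinates is injective on $\cV$ with probability at least $1-ne^{-qk_0/4}$.
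\item[(iii)] For any $\cV$, we can find in polynomial time a set $J$ such that $\cV|_{T\setminus J}$ is $k_0$-spread and has dimension at most $\dim\cV-|J|/k_0$.
\end{itemize}
\end{lemma}

\section{Reweighted Descent}\label{sec:rd}
Our basic procedure, Reweighted Descent (RD), has the following guarantee. In this section $n$ may be any upper bound on $n_1+n_2$.
\begin{theorem}\label{thm:rd}
There is an absolute constant $c_1\ge1$ for which the following holds. Let $1\le s\le d\le n$ and $1\le k_0\le n$ be integers. Let $\cV\subseteq\R^{n_2}$ be a $k_0$-spread space of dimension at most $d$, given as in Lemma~\ref{lem:spread}. Let $\Omega$ be sampled with probability $q\ge C\log n\log(2d)/k_0$.

With probability at least $1-n^{-12}$, simultaneously for all integer $M$ with $\norm M_\infty\le2^L$ and $\rank_{\cV}(M)\le s$, Algorithm~\ref{alg:rd} returns in time $\poly(n,L)$ sets $S,T$ and an integer matrix $\widehat X$ on $S\times T$, with $\norm{\widehat X}_\infty\le2^L$, such that:
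\begin{itemize}
\item[(a)] at most $c_1sk_0$ lines lie outside $S$ and $T$;
\item[(b)] the entries where $\widehat X$ differs from $M$ are covered by at most $c_1sk_0$ lines;
\item[(c)] $\rank_{\cV|_T}(\widehat X)\le c_1s$.
\end{itemize}
\end{theorem}
The case $\cV=\{0\}$ is already of interest. It says that a single random set of $O(nr\log n\log2r)$ positions suffices to recover $99\%$ of the rows and columns of \emph{all} square integer matrices of rank $r$ exactly.

{\bf Parameters}: Let $\eta$ be a small absolute constant with $1/\eta$ an integer, chosen in Lemma~\ref{lem:stall}. Put
\[
\eps=\eta^3,\qquad R=s/\eta,\qquad \rho=16/k_0 .
\]
Let $\tau$ be a sufficiently large polynomial in $n$ and $L$, divisible by $4$. Take $D$ from Lemma~\ref{lem:spread}(i) and let $\cW=D\cV$. The leverage scores of $\cW$ are at most $\rho/8$. Let $B$ be a matrix whose columns are an orthonormal basis of $\cW$.

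For $0\le l\le\lceil2\log_2n\rceil$, let $\omega_l$ be proportional to $2^{-l}$, with $\sum_l\omega_l=1$. Define
\[
\phi(\sigma)=\frac12\sum_l\omega_l\log(1+4^l\sigma^2),\qquad h(\sigma)=\sigma\phi'(\sigma).
\]
The function $\phi$ is a smooth substitute for $\log(1+\sigma)$. By Lemma~\ref{lem:phi},
\begin{equation}\label{eq:h}
0\le\phi'\le4,\qquad h\le1,\qquad h(\sigma)\ge\tfrac12\ \ (\sigma\ge1),\qquad h(\sigma)\ge\tfrac\sigma8\ \ (n^{-2}\le\sigma\le1).
\end{equation}

{\bf State}: RD maintains a matrix $X$ with $P_\Omega(X)=P_\Omega(M)$, row weights $w\in(0,1]^{n_1}$, column weights $z\in(0,1]^{n_2}$, and a magnification $t>0$. Write $\Pi=\Pi_z$ and
\[
\tX=t\diag(w)XD\diag(z),\qquad \tM=t\diag(w)MD\diag(z),\qquad Y=\tX(I-\Pi).
\]
Let $Y=\sum_a\sigma_au_av_a^\top$ be a singular value decomposition with all $\sigma_a>0$. The row scores, column scores and soft rank are
\[
\alpha_i=\sum_ah(\sigma_a)u_{ai}^2,\qquad \beta_j=\Pi_{jj}+\sum_ah(\sigma_a)v_{aj}^2,\qquad\gamma=\sum_ah(\sigma_a).
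\]
The gradient of $\sum_a\phi(\sigma_a)$ with respect to $Y$ is
\[
G=\sum_a\phi'(\sigma_a)u_av_a^\top=\sum_l\omega_l4^l(I+4^lYY^\top)^{-1}Y .
\]
It satisfies $G\Pi=0$ and $\norm G\le4$. Since $\alpha_i=(GY^\top)_{ii}$, $\beta_j=\Pi_{jj}+(G^\top Y)_{jj}$ and $\gamma=\tr GY^\top$, everything that RD uses can be computed in exact rational arithmetic.

To \emph{cover greedily} a set of positions means to choose a maximal subset with no two in one line, and to delete all lines through that subset. This removes every position in the set. If the set can be covered by $g$ lines, at most $2g$ lines are deleted.

\begin{algorithm}[t]
\caption{Reweighted Descent (RD)}\label{alg:rd}
\begin{algorithmic}[1]
\STATE {\bf Input}: $\Omega$, $P_\Omega(M)$, $\cV$, $s$, $k_0$, $L$
\STATE $X\leftarrow P_\Omega(M)$; set $t$ and all weights to $1$
\STATE Repeatedly apply the first applicable rule:
\STATE \quad (R1) If a line has score above $4\rho$, halve its weight.
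\STATE \quad (R2) If a line has weight below $1$ and score below $\rho/4$, double its weight.
\STATE \quad (R3) If $\gamma>4R$, halve $t$.
\STATE \quad (R4) If $\gamma<R/4$: leave the loop if $t=2^\tau$, and otherwise double $t$.
\STATE \quad (R5) If $|G_{ij}|>1/n$ for some $(i,j)\notin\Omega$, change $X_{ij}$ so that $\tX_{ij}$ drops by $\mathrm{sign}(G_{ij})/(4n^3)$.
\STATE \quad (R6) Report failure and stop.
\STATE Delete all lines of weight below $\xi:=2^{-\tau/4}$.
\STATE Cover greedily the remaining entries of $X$ that are not within $\xi$ of an integer in $[-2^L,2^L]$.
\STATE {\bf Output}: the remaining rows $S$ and columns $T$, and $X_{S,T}$ rounded to the nearest integers
\end{algorithmic}
\end{algorithm}

Call a state \emph{balanced} if none of (R1)--(R3) applies. The next lemma says that a balanced state with small error and small gradient has small soft rank.
\begin{lemma}\label{lem:stall}
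Let $\eta$ be a sufficiently small absolute constant. Consider a balanced state for which
\begin{equation}\label{eq:close}
\frob{(\tX-\tM)_{S_0,T_0}}^2\le\eps R\quad\text{for some $S_0,T_0$ that omit at most $\eps R/\rho$ lines.}
\end{equation}
If $|G_{ij}|\le1/n$ for all $(i,j)\notin\Omega$, then $\gamma<R/4$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:rd}]
Assume the event of Lemma~\ref{lem:kernel}, which does not depend on $M$.

{\bf RD does not fail.} Consider a balanced state and let $J=\{j:z_j<1\}$. By Lemma~\ref{lem:lev},
\[
\frac\rho4|J|\le\sum_{j\in J}\beta_j\le\gamma+\sum_{j\in J}\Pi_{jj}\le4R+\frac\rho8|J| .
\]
So $|J|\le32R/\rho$. Also $\Pi_{jj}\le\beta_j\le4\rho$. By \eqref{eq:h}, at most $8R$ singular values of $Y$ are at least $1$, and the others sum to at most $8\gamma+1/n\le33R$. Moreover $\rank\tM(I-\Pi)=\rank_{\cV}(M)\le s\le R$. Hence Lemma~\ref{lem:kernel} applies to $E=\tX-\tM$, and every balanced state satisfies \eqref{eq:close}. By Lemma~\ref{lem:stall}, (R6) is never reached.

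{\bf RD terminates.} Consider the potential
\[
\Phi=f+\rho\sum_i\log\frac1{w_i}+\rho\sum_j\log\frac1{z_j}+R\log\frac1t,\qquad
f=\sum_a\phi(\sigma_a)+\frac12\log\det(B^\top\diag(z)^2B).
\]
By Lemmas~\ref{lem:lev} and~\ref{lem:calc}, the derivatives of $f$ in $\log w_i$, $\log z_j$ and $\log t$ are $\alpha_i$, $\beta_j$ and $\gamma$. Also, $f$ is concave in each of $w_i^2$, $z_j^2$ and $t^2$ separately. So multiplying $w_i$, $z_j$ or $t$ by $c$ increases $f$ by at most $(c^2-1)/2$ times the corresponding derivative. Thus (R1) lowers $\Phi$ by at least $(\frac32-\log2)\rho$, and (R2) lowers it by at least $(\log2-\frac38)\rho$. The same holds for (R3) and (R4) with $R$ in place of $\rho$.

Rule (R5) adds $\mp e_ie_j^\top(I-\Pi)/(4n^3)$ to $Y$. By Lemma~\ref{lem:phi} and $G\Pi=0$, it lowers $\Phi$ by at least $\frac1{4n^4}-\frac{2n^2}{16n^6}=\frac1{8n^4}$. Hence every move lowers $\Phi$ by at least $1/(8n^4)$.

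Initially $\Phi\le Cn(L+\log n)\le\tau$. Lemma~\ref{lem:lev} gives $f\ge-\frac\rho8\sum_j\log(1/z_j)$, and $t\le2^\tau$ throughout. So at all times
\begin{equation}\label{eq:pot}
\tau\ \ge\ \Phi\ \ge\ \frac{7\rho}8\Big(\sum_i\log\frac1{w_i}+\sum_j\log\frac1{z_j}\Big)-R\tau .
\end{equation}
There are therefore at most $16n^4R\tau$ moves. The weights and $t$ are powers of two with polynomially bounded exponents, and each change to $X$ is, up to sign, such a power divided by $4n^3$. So all numbers have polynomial length.

{\bf The output.} By \eqref{eq:pot}, only $O(R/\rho)=O(sk_0)$ weights are below $\xi$. At the positions that survive their deletion, the scale factor $tw_iD_{jj}z_j$ is at least $2^{\tau/2}\min_jD_{jj}\ge R/\xi$, because $\tau$ is large. The final state is balanced and so satisfies \eqref{eq:close}. Hence $|X_{ij}-M_{ij}|\le\xi$ at the surviving positions in $S_0\times T_0$. It follows that the greedy cover deletes at most $2\eps R/\rho$ lines, and that rounding is correct on $(S\cap S_0)\times(T\cap T_0)$. This proves (a) and (b).

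In the final state $\gamma<R/4$, so fewer than $R$ singular values of $Y$ are at least $1$. Remove the other singular components of $Y$ from $\tX$ and undo the scaling. This gives $X'$ with $\rank_{\cV}(X')\le R$ and $\norm{\widehat X-X'_{S,T}}_\infty\le2\xi$. Stack the given spanning vectors of $\cV$, restricted to $T$, on top of $\widehat X$. Any minor of order $\dim\cV|_T+R+1$ of this matrix is an integer. The corresponding minor for $X'_{S,T}$ is zero, and the two differ by at most $n!\,n(2^L+1)^n\cdot2\xi<1$. So all these minors vanish, which proves (c).
\end{proof}

\section{Stagewise Reweighted Descent}\label{sec:stage}
Put $d=\lceil(1+2c_1)r\rceil$ and $k_0=\lfloor k/c_2\rfloor$, where $c_2$ is a large absolute constant. A \emph{batch} is an independent sample at a rational rate $q=\Theta(\log n\log(2d)/k_0)$ large enough for Theorem~\ref{thm:rd}.

A stage of St-RD starts with a subspace of $\row(M)$ of codimension at most $s$. It ends with all but $O(sk_0)$ columns of $M$ known exactly. These columns span a subspace of $\col(M)$ of codimension at most $s/2$, and the next stage works on the transpose. Within a stage, the first three steps below form a \emph{round}, and rounds are repeated until no rank is missing.
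\begin{itemize}
\item {\bf (Step I) Complete most lines.} Run RD modulo the current subspace.
\item {\bf (Step II) Remove visible errors.} Use two new batches to delete the lines on which RD is badly wrong. Some errors may survive, but only a few in each column.
\item {\bf (Step III) Enlarge the subspace.} Add the completed rows, and delete a few columns to keep the subspace spread.
\item {\bf (Step IV) Fill in the rows.} Once the subspace contains every row restricted to the remaining columns, solve one linear system per row.
\end{itemize}

\begin{algorithm}[t]
\caption{Stagewise Reweighted Descent (St-RD)}\label{alg:stage}
\begin{algorithmic}[1]
\STATE {\bf Input}: $\Omega$, $P_\Omega(M)$, $p$, $r$, $k$, $L$. If every entry is observed, output $M$.
\STATE Split the sample into batches. Set $\cV\leftarrow\{0\}$ and $s\leftarrow r$.
\LOOP
\STATE $T\leftarrow$ all columns, $s'\leftarrow s$
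\WHILE{$s'\ge1$}
\STATE (I) Run RD on a new batch of $M_{:,T}$ with $\cV,s',k_0$. Call the output $S,T',\widehat X$.
\STATE (II) Cover greedily the positions in $S\times T'$ where a new batch shows $\widehat X\ne M$. Update $S,T'$.
\STATE (II) Delete from $T'$ each column in which another new batch shows at least $\log n$ errors in the rows $S$.
\STATE (III) $\cV\leftarrow\cV|_{T'}+\row(\widehat X_{S,T'})$. Find $J\subseteq T'$ by Lemma~\ref{lem:spread}(iii).
\STATE (III) $T\leftarrow T'\setminus J$, \ $\cV\leftarrow\cV|_T$, \ $s'\leftarrow\lfloor s'/2\rfloor$
\ENDWHILE
\STATE (IV) For each row of $M_{:,T}$, find the vector of $\cV$ that agrees with it on a new batch.
\STATE If $s=0$, {\bf output} these rows, in the original orientation, and stop.
\STATE $\cV\leftarrow\col(M_{:,T})$, \ $s\leftarrow\lfloor s/2\rfloor$, and transpose the problem.
\ENDLOOP
\end{algorithmic}
\end{algorithm}

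\subsection{Analysis of St-RD (Proof of Theorem~\ref{thm:main})}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $p<1$. Then $k$ exceeds any prescribed constant, so $k_0\ge1$, and $d\le n$ because $kr\le n$.

There are $O(\log2r)$ stages with $O(\log2r)$ rounds each. So we need $b=O(\log^22r)$ batches, and the hypothesis gives $bq\le p$. To simulate them, keep each observed position with probability $(1-(1-q)^b)/p$. Assign each kept position to batches according to $b$ independent coins of bias $q$, conditioned on at least one success. The resulting batches are independent and have rate $q$. When analyzing a batch we condition on all earlier ones. Each batch will fail with probability $O(n^{-12})$, for a total of at most $n^{-10}$. The constants in $O(\cdot)$ below do not depend on $c_2$.

Consider a stage that starts with $\cV^0\subseteq\row(M)$ of codimension at most $s$. We claim that before each round, and after the last,
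\begin{equation}\label{eq:inv}
\cV\text{ is $k_0$-spread},\qquad\cV\supseteq\cV^0|_T,\qquad\rank_{\cV}(M_{:,T})\le s' .
\end{equation}
This is true at the start. The space $\cV$ is always spanned by known integer vectors with entries bounded by $2^L$. By Theorem~\ref{thm:rd}(c), a round adds at most $c_1s'$ to its dimension. The values of $s'$ sum to at most $2s$, so $\dim\cV\le d$ throughout. Now suppose that \eqref{eq:inv} holds before a round.

{\bf Step I}: By Theorem~\ref{thm:rd}, at most $g:=c_1s'k_0$ lines are deleted. The errors of $\widehat X$ are covered by a set $I_0$ of rows and a set $J_0$ of columns with $|I_0|+|J_0|\le g$.

{\bf Step II}: The greedy cover deletes at most $2g$ lines, and the batch contains none of the remaining errors. There are at most $(n+1)^{2g}$ choices of deleted lines. A fixed set of $x$ positions is missed with probability at most $e^{-qx}$. By a union bound, $O(g\log n/q)$ errors remain.

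By the Chernoff bound, the next batch contains $O(g\log n)$ of these errors, so $O(g)$ more columns are deleted. A column with more than $k_0$ errors has at least $qk_0\ge C\log n$ of them observed in expectation. By the Chernoff bound again, every such column is deleted. So $O(g)$ lines have been deleted in this round so far, and each column of $(\widehat X-M)_{S,T'}$ has at most $k_0$ nonzero entries.

{\bf Step III}: We show that the surviving errors lie in few rows. Let $Z=(\widehat X-M)_{S\setminus I_0,\,T'}$, and let $\cV$ and $T$ have their values from the start of the round. Relative rank does not increase under restriction, so $\rank_{\cV|_{T'}}(Z)\le(c_1+1)s'$.

The rows of $Z$ are supported on $J_0$. So each vector in $\row(Z)\cap\cV|_{T'}$ is the restriction of a vector of $\cV$ supported on $J_0\cup(T\setminus T')$. Since $\cV$ is $k_0$-spread, this intersection has dimension $O(g/k_0)=O(s')$. Hence $\rank Z=O(s')$. Choose a basis among the columns of $Z$. Each basis column has at most $k_0$ nonzero entries, so $Z$ has only $O(s'k_0)$ nonzero rows.

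Thus all but $O(s'k_0)$ rows of $M_{:,T'}$ are rows of $\widehat X_{S,T'}$. Since $M$ is $k$-spread, the corresponding full rows of $M$ span a subspace of $\row(M)$ of codimension $O(s'k_0/k)$. This is at most $s'/2$ when $c_2$ is large. So the last part of \eqref{eq:inv} holds after the update. The first part follows from Lemma~\ref{lem:spread}(iii), and the second is clear.

{\bf Step IV}: When $s'=0$, every row of $M_{:,T}$ lies in $\cV$. By Lemma~\ref{lem:spread}(ii) and a union bound, all these rows are found exactly.

It remains to count the lost columns. Let $m_1=O(sk_0)$ be the number deleted in Steps I and II during the stage, and let $m_2$ be the number deleted in Step III. At the end of the stage, \eqref{eq:inv} and Lemma~\ref{lem:spread}(iii) give
\[
\dim\cV^0-\frac{m_1+m_2}k\ \le\ \dim\cV^0|_T\ \le\ \dim\cV\ \le\ \dim\cV^0+2c_1s-\frac{m_2}{k_0}.
\]
Since $k\ge2k_0$, we get $m_2\le4c_1sk_0+m_1$. So $m_1+m_2=O(sk_0)$, which is at most $sk/2$ when $c_2$ is large. Therefore $\rank M_{:,T}\ge r-s/2$, as the next stage requires. The stage with $s=0$ deletes no column and outputs $M$. Every step takes polynomial time.
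\end{proof}

\subsection{Instance Optimality (Proof of Theorem~\ref{thm:inst})}
\begin{proof}[Proof of Theorem~\ref{thm:inst}]
Suppose a nonzero $x\in\col(M)$ vanishes at all observed positions of column $j$. Then $M+xe_j^\top$ is a second solution of \eqref{eq:prob}. So if a $g$-dimensional subspace of $\col(M)$ is supported on a set $I$ of rows, uniqueness requires at least $g$ samples from $I$ in every column. The same holds with rows and columns exchanged.

(a) By Markov's inequality, $p^*(M)|I|\ge g/2$. So the largest spread $k$ of $M$ satisfies $1/k\le2p^*(M)$, and Theorem~\ref{thm:main} gives the first claim. The algorithm need not know the spread, since it can use the value of $k$ for which the hypothesis of Theorem~\ref{thm:main} is tight.

Now let $M$ be square. We may assume $p^*=p^*(M)\le1/2$. Because $k$ is the largest spread, one of the two spaces, say $\col(M)$, contains a nonzero vector with at most $kr$ nonzero entries. Every column must be sampled on its support. Hence $(1-(1-p^*)^{kr})^{n_2}\ge1/2$, and so $e^{-2p^*kr}\le(1-p^*)^{kr}\le1/n_2$. This gives $(\log n)/k\le Crp^*$, which proves the second claim.

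(b) Markov's inequality, applied to a column of least weight, gives $b_{\min}\sum_{i\in I}a_i\ge g/2$. Form $\bar M$ by repeating row $i$ of $M$ exactly $\lceil a_i/a_{\min}\rceil$ times and column $j$ exactly $\lceil b_j/b_{\min}\rceil$ times. It has rank $r$ and $\bar n$ lines. The inequality above and its transpose show that $\bar M$ is $k$-spread with $k=1/(2a_{\min}b_{\min})$.

Let $\bar p$ be the rate that Theorem~\ref{thm:main} requires for $\bar M$. At this rate, some copy of position $(i,j)$ is sampled with probability at most
\[
\min\Big\{1,\frac{4\bar p\,a_ib_j}{a_{\min}b_{\min}}\Big\}\le\min\{1,\lambda a_ib_j\}.
\]
So we can simulate a uniform sample of $\bar M$ by thinning and conditional assignment, as we did for batches. Theorem~\ref{thm:main} then recovers $\bar M$, and with it $M$.
\end{proof}

\section{Discussion and Conclusions}\label{sec:conc}
We have shown that exact completion from random entries is tractable on every instance, once the sampling rate exceeds the uniqueness threshold of that instance by a polylogarithmic factor. For square matrices of bounded rank under uniform sampling, a constant factor is enough.

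Several questions remain. We do not know whether the factor $\log^3(2r)$ can be removed, or whether the same guarantee is possible in near linear time. Our result for product distributions assumes known weights. Finally, our rounding and error tests rely on exact data. Under additive noise a row of tiny norm carries almost no information, so a noisy theory would need a benchmark that accounts for scale.

\appendix
\section{Preliminaries}
We first record how projections and singular values respond to reweighting. The monotonicity in the next lemma also appears in \cite{CLM15}.
\begin{lemma}\label{lem:lev}
Let the columns of $B$ be an orthonormal basis of $\cW$, whose leverage scores are $\ell_j=\norm{B_j}^2$. Let $\Lambda(z)=\frac12\log\det(B^\top\diag(z)^2B)$. Then $\Lambda$ is concave in $(z_j^2)_j$, and $\partial\Lambda/\partial\log z_j=(\Pi_z)_{jj}$. For $z\in(0,1]^{n_2}$ and $J=\{j:z_j<1\}$,
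\[
\Lambda(z)\ge\sum_j\ell_j\log z_j,\qquad\sum_{j\in J}(\Pi_z)_{jj}\le\sum_{j\in J}\ell_j .
\]
\end{lemma}
\begin{proof}
Concavity is that of $\log\det$. The derivative is $z_j^2B_j(B^\top\diag(z)^2B)^{-1}B_j^\top=(\Pi_z)_{jj}$. Rotate the basis so that $B^\top\diag(z)^2B$ is diagonal. Jensen's inequality then gives
\[
2\Lambda=\sum_a\log\sum_jB_{ja}^2z_j^2\ge\sum_j\ell_j\log z_j^2 .
\]
Finally, $B^\top\diag(z)^2B\preceq I$, so $(\Pi_z)_{jj}\ge\ell_j$ for $j\notin J$. Both sets of leverage scores sum to $\dim\cW$, which gives the last inequality.
\end{proof}

\begin{lemma}\label{lem:calc}
Fix a matrix $K$, and let $Y=t\diag(w)K\diag(z)(I-\Pi_z)=\sum_a\sigma_au_av_a^\top$ with all $\sigma_a>0$. Let $\psi$ be smooth on $(0,\infty)$. Then $\sum_a\psi(\sigma_a)$ is differentiable for positive $w,z,t$, and its derivatives in $\log w_i$, $\log z_j$ and $\log t$ are
\[
\sum_a\sigma_a\psi'(\sigma_a)u_{ai}^2,\qquad\sum_a\sigma_a\psi'(\sigma_a)v_{aj}^2,\qquad\sum_a\sigma_a\psi'(\sigma_a).
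\]
For $\psi=\phi$, it is concave in each of $w_i^2$, $z_j^2$ and $t^2$ separately.
\end{lemma}
\begin{proof}
The rank of $Y$ is always $\rank_{\cW}(K)$. So locally the function equals $\tr\chi(YY^\top)$, for a smooth $\chi$ that vanishes near $0$ and has $\chi(\sigma^2)=\psi(\sigma)$ near each $\sigma_a$. Its differential is
\[
\sum_a\frac{\psi'(\sigma_a)}{2\sigma_a}\,u_a^\top d(YY^\top)\,u_a .
\]
For fixed $x$,
\begin{equation}\label{eq:env}
x^\top YY^\top x=t^2\min_{v\in\cW}\sum_jz_j^2\big((K^\top\diag(w)x)_j-v_j\big)^2 .
\end{equation}
By the envelope theorem, the derivative of this in $\log z_j$ is $2(Y^\top x)_j^2$. Its derivatives in $\log w_i$ and $\log t$ are $2x_i(YY^\top x)_i$ and $2x^\top YY^\top x$. Taking $x=u_a$ gives the three formulas.

By \eqref{eq:env}, $YY^\top$ is concave in $z_j^2$ in the semidefinite order. The matrix $Y^\top Y$ is affine in $w_i^2$ and in $t^2$. Concavity for $\phi$ follows because $\log\det(I+4^lYY^\top)=\log\det(I+4^lY^\top Y)$, and $\log\det$ is concave and monotone.
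\end{proof}

\begin{lemma}\label{lem:phi}
The bounds \eqref{eq:h} hold. Adding $\Delta$ to $Y$ increases $\sum_a\phi(\sigma_a)$ by at most $\ip G\Delta+2n^2\frob\Delta^2$.
\end{lemma}
\begin{proof}
Put $x_l=2^l\sigma$, and note that $2^{-l-1}\le\omega_l\le2^{-l}$. Then $\phi'(\sigma)\le\sum_l\min(x_l,1/x_l)\le4$. Also $h(\sigma)=\sum_l\omega_lx_l^2/(1+x_l^2)$, which is at most $1$, and is at least $1/2$ for $\sigma\ge1$. For $n^{-2}\le\sigma<1$, the first $l$ with $x_l\ge1$ has $\omega_l\ge\sigma/4$ and contributes at least $\sigma/8$.

By concavity of $\log\det$, adding $\Delta$ increases $\frac12\log\det(I+4^lYY^\top)$ by at most
\[
\tfrac12 4^l\tr\big[(I+4^lYY^\top)^{-1}(Y\Delta^\top+\Delta Y^\top+\Delta\Delta^\top)\big].
\]
Sum over $l$ with weights $\omega_l$, and use $\frac12\sum_l\omega_l4^l\le2n^2$.
\end{proof}

\section{Proof of Lemma~\ref{lem:kernel}}
We first state a bound for matrices whose mass is spread over many lines. We then reduce the general case to it by reweighting, and finally prove the bound.

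\subsection{Flat Matrices}
Call $E$ \emph{$(R,\rho)$-flat} if $E=A+FQ^\top$ and, for some $z\in(0,1]^{n_2}$ with at most $R/\rho$ coordinates below $1$:
\begin{itemize}
\item $A=A\Pi_z$, and $(\Pi_z)_{jj}\le\rho$ for all $j$;
\item each of $A$, $F$, $Q$ has squared Frobenius norm at most $R$ and squared row norms at most $\rho$.
\end{itemize}
\begin{lemma}\label{lem:flat}
Fix $\cW$ of dimension at most $d$, and numbers $R\in[1,n^2]$, $\rho\in[1/n,1]$ and $\theta\in[n^{-2},1/2]$. Let $\Omega$ have rate $q$. With probability at least $1-n^{-12}$, every $(R,\rho)$-flat $E$ with $P_\Omega(E)=0$ satisfies
\[
\frob E^2\le C\Big(\frac1n+\theta^2R(R+d)+\frac{R\rho\log n\,\log(1/\theta)}q\Big).
\]
\end{lemma}

\subsection{Detailed Proof of Lemma~\ref{lem:kernel}}
Put $\rho_1=300\rho/\eps$ and $R_1=9900R/\eps$, so that $R_1/\rho_1=33R/\rho$. Apply Lemma~\ref{lem:flat} with $(R_1,\rho_1)$ and $\theta^2=c\eps^2/(R_1+d)$, where $c$ is a small absolute constant. These parameters are in range when $C_\eps$ is large, because $q\le1$ forces $\rho$ to be small and $n$ to be large. Since $R\le d/\eps$, we have $\log(1/\theta)=O_\eps(\log2d)$. So with probability at least $1-n^{-12}$,
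\begin{equation}\label{eq:flat}
\text{every $(R_1,\rho_1)$-flat matrix that vanishes on $\Omega$ has squared Frobenius norm at most $\eps R$.}
\end{equation}
The rest of the proof is deterministic. Let $z$ and $E$ satisfy (i) and (ii). Let the columns of $B'$ be an orthonormal basis of $\diag(z)\cW$. For $x\in(0,1]^{n_1}$, $y\in(0,1]^{n_2}$ and $t\in(0,1]$, let $\Pi'$ be the projection onto $\diag(y)\diag(z)\cW$, and put
\[
E'=t\diag(x)E\diag(y),\qquad Y'=E'(I-\Pi').
\]
Over this domain, minimize
\[
\Psi=\frac12\frob{E'}^2+\nuc{Y'}+\frac12\log\det(B'^\top\diag(y)^2B')+\rho_1\sum_i\log\frac1{x_i}+\rho_1\sum_j\log\frac1{y_j}+100R\log\frac1t .
\]
By Lemma~\ref{lem:lev} and (i), the determinant term is at least $-4\rho\sum_j\log(1/y_j)$. So $\Psi\to\infty$ when any variable tends to $0$, and a minimizer exists.

At the minimizer, take a singular value decomposition $Y'=U\Sigma V^\top$, and let $F=U\Sigma^{1/2}$ and $Q=V\Sigma^{1/2}$. By Lemmas~\ref{lem:lev} and~\ref{lem:calc}, the first order conditions are
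\[
\norm{E'_i}^2+\norm{F_i}^2\le\rho_1,\qquad
\norm{E'e_j}^2+\norm{Q_j}^2+\Pi'_{jj}\le\rho_1,\qquad
\frob{E'}^2+\nuc{Y'}\le100R .
\]
They hold with equality when $x_i<1$, $y_j<1$ and $t<1$, respectively.

Note that $\frob F^2=\frob Q^2=\nuc{Y'}$. Summing the row equalities shows that at most $100R/\rho_1$ rows have $x_i<1$. Let $J'=\{j:y_j<1\}$. Summing the column equalities and using Lemma~\ref{lem:lev} gives $\rho_1|J'|\le100R+4\rho|J'|$, so $|J'|\le200R/\rho_1$. Altogether, at most $300R/\rho_1=\eps R/\rho$ lines are reweighted.

The vector $(y_jz_j)_j$ therefore has at most $33R/\rho$ coordinates below $1$. So the decomposition $E'=E'\Pi'+FQ^\top$ shows that $E'$ is $(R_1,\rho_1)$-flat. It vanishes on $\Omega$, and \eqref{eq:flat} gives $\frob{E'}^2\le\eps R$.

It remains to show that $t=1$. The rows of $E\Pi_z\diag(y)$ lie in the range of $\Pi'$. Hence
\[
Y'=t\diag(x)(H+N)\diag(y)(I-\Pi')
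\]
is a matrix of rank at most $40R$ plus a matrix of nuclear norm at most $40R$. By Weyl's inequalities, its singular values after the first $\lfloor40R\rfloor$ sum to at most $40R$. Thus
\[
\nuc{Y'}\le\sqrt{40R}\,\frob{Y'}+40R\le47R .
\]
So the third first order condition is strict, and $t=1$. Consequently $E=E'$ outside the reweighted lines, which proves the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:flat}}
We need a covering estimate that depends on the dimensions only through $\log n$. Its proof adapts the Gaussian shift argument for the dual Sudakov inequality \cite{LT91}.
\begin{lemma}\label{lem:net}
Let $m\ge1$ and $0<\delta\le2$. Consider the matrices $FQ^\top$ of a fixed size, with at most $n$ lines, where the rows of $F,Q$ have norm at most $1$ and $\frob F^2,\frob Q^2\le m$. This set has a $\delta$-net in $\norm\cdot_\infty$ of size $\exp(Cm\delta^{-2}\log n)$.
\end{lemma}
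\begin{proof}
Let $\ell=\lceil C\delta^{-2}\log n\rceil$. By the Johnson--Lindenstrauss lemma \cite{JL84}, there are $F',Q'$ with $\ell$ columns such that $\norm{F'Q'^\top-FQ^\top}_\infty\le\delta/8$ and each squared row norm is at most doubled. Let $\Xi,\Xi'$ have the same shapes as $F',Q'$ and independent $N(0,1/\ell)$ entries. Let $\mathcal S$ be the set of pairs $(\Xi,\Xi')$ for which all entries of $\Xi Q'^\top$, $F'\Xi'^\top$ and $\Xi\Xi'^\top$ are at most $\delta/8$ in absolute value. This set is symmetric about the origin, and Gaussian tail bounds show that it has probability at least $1/2$.

Shifting a symmetric set by a vector $v$ multiplies its measure under this Gaussian by at least $e^{-\ell\norm v^2/2}$. This follows by averaging the density ratio over $\pm v$. So $(F',Q')+\mathcal S$ has probability at least $\frac12e^{-2\ell m}$. On this event, $\norm{\Xi\Xi'^\top-FQ^\top}_\infty\le\delta/2$. The events for two matrices at distance more than $\delta$ are therefore disjoint. So a maximal family of matrices at pairwise distances more than $\delta$ has size at most $2e^{2\ell m}$, and it is a $\delta$-net.
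\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Let $E=A+FQ^\top$ be flat, and write $\Pi=\Pi_z$.

{\bf Step I: Blocks.} For powers of two $a,b\in[n^{-3},2\rho)$, let
\[
I_a=\{i:a/2<\max(\norm{A_i}^2,\norm{F_i}^2)\le a\},\qquad
J_b=\{j:b/2<\max(\Pi_{jj},\norm{Q_j}^2)\le b\}.
\]
Since $A_{ij}=A_i\Pi e_j$ and $\norm{\Pi e_j}^2=\Pi_{jj}$, we have $|E_{ij}|\le2\sqrt{ab}$ on $I_a\times J_b$. In the same way, the positions in no block contribute at most $4/n$ to $\frob E^2$. Define
\[
g_b=|\{j:\norm{Q_j}^2>b/2\}|+\frac1b\sum_{j\in J_b}\norm{Q_j}^2,\qquad m_{ab}=\lceil|I_a|+g_b+R/\rho\rceil\le n^4 .
\]
Summing geometric series gives $\sum_aa=\sum_bb\le4\rho$ and $\sum_bbg_b\le5R$. Also $\sum_aa|I_a|\le4R$ and $\sum_bb|J_b|\le2(R+d)$. Therefore
\begin{equation}\label{eq:budget}
\sum_{a,b}ab\,m_{ab}\le CR\rho,\qquad\sum_{a,b}ab\,|I_a||J_b|\le8R(R+d).
\end{equation}

{\bf Step II: Describing a block.} Fix $a,b$, an integer $m\le n^4$ and a level $\delta\in[n^{-2},2]$. Put $u=\delta\sqrt{ab}/8$. For flat matrices with $m_{ab}=m$, we show that $I_a$, $J_b$ and an entrywise $3u$-approximation of $E_{I_a,J_b}$ can be chosen from a list of size $\exp(Cm\delta^{-2}\log n)$. The list does not depend on $\Omega$. A member is specified in four parts.

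\emph{The projection.} Let $\nu$ be the power of two in $(n^{-12}/2,n^{-12}]$. Let $\widehat\Pi$ be $\Pi$ with its entries rounded up to multiples of $\nu$. Choose a set of $g=\min(n_2,\lfloor R/\rho\rfloor)$ coordinates outside which $z_j=1$. There are at most $n^g$ choices. The entries of $\Pi$ are then ratios of polynomials of degree at most $2n$ in $g$ variables, with a common positive denominator. So $\widehat\Pi$ is determined by the signs of at most $n^{15}$ polynomials of degree at most $2n$. Warren's bound \cite{War68,Alo95} says that $N\ge g$ real polynomials of degree at most $\Delta$ in $g$ variables have at most $(8e\Delta N/g)^g$ sign patterns in $\{-,0,+\}^N$. Hence there are $n^{O(m)}$ possibilities for $\widehat\Pi$.

\emph{The index sets.} We have $|I_a|\le m$. Since $b/2$ is a multiple of $\nu$, the set $J_b$ is determined by $\widehat\Pi$ and the two sets $\{j:\norm{Q_j}^2>b/2\}$ and $\{j:\norm{Q_j}^2>b\}$. Each has size at most $m$. This gives $n^{O(m)}$ possibilities.

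\emph{The matrix $A$.} We use a perceptron argument, as in \cite{Zha02}. Work on the rows $I_a$ and start from $A'=0$. While $|(A-A')_{ij}|>u$ at some position of the block, add $\pm(u/b)e_ie_j^\top\Pi$ to $A'$, with the sign of $(A-A')_{ij}$. Since $(A-A')\Pi=A-A'$ and $\Pi_{jj}\le b$, this lowers $\frob{A-A'}^2$ by at least $u^2/b$. The initial value is at most $am$. So there are at most $abm/u^2=64m/\delta^2$ steps, each specified by a position and a sign. Replacing $\Pi$ by $\widehat\Pi$ in the final sum changes each entry by at most $am\nu/u$. This is at most $u$, because $u^2/(am)\ge n^{-11}/64$. So we have a $2u$-approximation of $A$ on the block.

\emph{The matrix $FQ^\top$.} Apply Lemma~\ref{lem:net} with precision $\delta/8$ to the rows $I_a$ of $F/\sqrt a$ and the rows $J_b$ of $Q/\sqrt b$. This gives a $u$-approximation.

{\bf Step III: Union bound.} Let $\delta$ range over the numbers $\theta,2\theta,4\theta,\dots$ that are at most $2$. To each member $\widehat E$ of a list, associate the set of positions in its block where $|\widehat E_{ij}|>4u$. There are $\poly(n)$ choices of $(a,b,m,\delta)$, and a fixed set of size $x$ misses $\Omega$ with probability at most $e^{-qx}$. So with probability at least $1-n^{-12}$, every associated set that misses $\Omega$ has size at most $Cm\log n/(\delta^2q)$.

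Now suppose $P_\Omega(E)=0$, and let $\widehat E$ be the approximation of a block of $E$. Its associated set lies in the support of $E$, so it misses $\Omega$. It also contains every position of the block with $|E_{ij}|>8u$. Hence
\[
\big|\{(i,j)\in I_a\times J_b:|E_{ij}|>\delta\sqrt{ab}\}\big|\le\frac{Cm_{ab}\log n}{\delta^2q}.
\]
The entries with $\delta\sqrt{ab}<|E_{ij}|\le2\delta\sqrt{ab}$ thus contribute at most $Cab\,m_{ab}\log n/q$ to the squared norm. Summing over the $O(\log(1/\theta))$ levels,
\[
\frob{E_{I_a,J_b}}^2\le\theta^2ab\,|I_a||J_b|+\frac{Cab\,m_{ab}\log n\,\log(1/\theta)}q .
\]
Summing over blocks and using \eqref{eq:budget} completes the proof.
\end{proof}

\section{Proof of Lemma~\ref{lem:spread}}
We may assume $\cV\ne\{0\}$.

(i) Let the columns of $B$ be a basis of $\cV$ chosen from the given integer vectors. Start from $D=I$. While some coordinate of $D\cV$ has leverage score $\ell>2/k_0$, halve the corresponding entry of $D$. This multiplies $\det(B^\top D^2B)$ by $1-3\ell/4\le e^{-3/(2k_0)}$.

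Suppose that $m$ steps have been made and $D_{jj}=2^{-m_j}$. Choose a basis among the rows of $B$ greedily, in order of increasing $m_j$. Since $\cV$ is $k_0$-spread, for each $x\ge1$ this basis contains at most $|\{j:m_j\ge x\}|/k_0$ rows with $m_j\ge x$. Summing over $x$, its exponents $m_j$ total at most $m/k_0$. Nonzero minors of $B$ are at least $1$ in absolute value, so the Cauchy--Binet formula gives
\[
4^{-m/k_0}\le\det(B^\top D^2B)\le e^{-3m/(2k_0)}\det(B^\top B).
\]
Since $3/2-\log4>1/9$, we get $m\le9k_0\log\det(B^\top B)\le\poly(n,L)$.

(ii) Scaling coordinates does not affect injectivity. By (i), we may take an orthonormal basis matrix $B$ with $\norm{B_j}^2\le2/k_0$. The sum of $B_j^\top B_j$ over the kept coordinates has mean $qI$. The matrix Chernoff bound \cite{Tro12} says that a sum of independent positive semidefinite $d\times d$ matrices of norm at most $\ell$, with mean $qI$, is singular with probability at most $de^{-q/(2\ell)}$. Take $\ell=2/k_0$.

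(iii) The function $J\mapsto|J|+k_0\dim\cV|_{T\setminus J}$ is submodular and can be evaluated in polynomial time. So a minimizer $J$ can be found in polynomial time \cite{GLS81}. Comparing $J$ with its supersets shows that $\cV|_{T\setminus J}$ is $k_0$-spread. Comparing it with the empty set gives the dimension bound.\qed

\section{Proof of Lemma~\ref{lem:stall}}
Write $S=S_0$ and $T=T_0$, and let $I_S,I_T$ be the coordinate projections. Let $E=I_S(\tX-\tM)I_T$. Then $P_\Omega(E)=0$ and $\frob E^2\le\eps R$. Recall that $s=\eta R$ and $\eps=\eta^3$. The constants in $O(\cdot)$ below do not depend on $\eta$. We will show that $\gamma=O(\eta R)$.

All scores are at most $4\rho$, so
\begin{equation}\label{eq:omit}
\sum_{i\notin S}\alpha_i\le4\eps R,\qquad\sum_{j\notin T}\beta_j\le4\eps R .
\end{equation}
Split $Y=H+N$, where $H=U\Sigma V^\top$ contains the $g$ singular values that exceed $\eta$. By \eqref{eq:h} and $\gamma\le4R$,
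\begin{equation}\label{eq:tail}
\norm N\le\eta,\qquad\nuc N\le33R,\qquad\frob N^2\le33\eta R .
\end{equation}

{\bf Step I: Removing the known subspace.} Let $\Pi_T$ be the projection onto the range of $I_T\Pi$. Then $\Gamma=I_T-\Pi_T$ is an orthogonal projection with $I_T\Gamma=\Gamma$ and $\Pi\Gamma=0$. Hence
\begin{equation}\label{eq:gamma}
E\Gamma=I_S(H+N-\tM)\Gamma,\qquad\rank(\tM\Gamma)\le s .
\end{equation}
Choose an orthonormal basis $(b_a)$ of the range of $\Pi$ consisting of eigenvectors of $\Pi I_T\Pi$, with eigenvalues $\lambda_a$. The vectors $I_Tb_a/\sqrt{\lambda_a}$ with $\lambda_a>0$ form an orthonormal basis of the range of $\Pi_T$. Their images under $\Pi$ have squared norms $\lambda_a$. By \eqref{eq:omit},
\begin{equation}\label{eq:angle}
\frob{\Pi_T(I-\Pi)}^2=\sum_{\lambda_a>0}(1-\lambda_a)\le\sum_{j\notin T}\Pi_{jj}\le4\eps R .
\end{equation}

{\bf Step II: There are few large singular values.} Put $\zeta=32\eta^2R$. We have $h(\sigma)\ge\eta/8$ for $\sigma>\eta$, and $V=(I-\Pi)V$. So \eqref{eq:omit} and \eqref{eq:angle} show that each of
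\[
\frob{(I-I_S)U}^2,\qquad\frob{(I-I_T)V}^2,\qquad\frob{\Pi_TV}^2
\]
is at most $\zeta$. Let $A_1=U^\top I_SU$ and $A_2=V^\top\Gamma V$. These matrices lie between $0$ and $I$, with $\tr(I-A_1)\le\zeta$ and $\tr(I-A_2)\le2\zeta$. So together they have at most $6\zeta$ eigenvalues below $1/2$. Raising those eigenvalues to $1/2$ changes $A_1\Sigma A_2$ by a matrix of rank at most $6\zeta$. It produces a $g\times g$ matrix whose singular values are all at least $\eta/4$.

On the other hand, \eqref{eq:gamma} and $U^\top N=0$ give
\[
A_1\Sigma A_2=U^\top I_S\tM\Gamma V+U^\top E\Gamma V+U^\top(I-I_S)N\Gamma V .
\]
The first term has rank at most $s$. The other two have Frobenius norms at most $\sqrt{\eps R}$ and $\eta\sqrt\zeta$. By the Eckart--Young theorem,
\[
(g-s-6\zeta)\,\frac{\eta^2}{16}\le2\eps R+2\eta^2\zeta .
\]
Therefore $g\le s+38\zeta+32\eta R=O(\eta R)$.

{\bf Step III: The small singular values contribute little.} Their contribution to $\gamma$ is $\ip GN$. Let $K=I_SNI_T-E$. Then $K=KI_T$, and $\frob K=O(\sqrt{\eta R})$ by \eqref{eq:tail}. Write
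\[
N=(N-I_SNI_T)+E+K\Gamma+K\Pi_T .
\]
We bound the inner product of $G$ with each term, using $\norm G\le4$.
\begin{itemize}
\item Factor $N=FQ^\top$ by splitting each singular value evenly. Then $\frob F^2=\frob Q^2\le33R$. For $\sigma\le1$ we have $\sigma\le8h(\sigma)+n^{-2}$. So by \eqref{eq:omit}, both $\frob{(I-I_S)F}^2$ and $\frob{(I-I_T)Q}^2$ are at most $32\eps R+1/n\le33\eps R$. Hence $\nuc{N-I_SNI_T}\le66\sqrt\eps R=O(\eta R)$.
\item The matrix $E$ vanishes on $\Omega$, and $|G_{ij}|\le1/n$ elsewhere. Hence $|\ip GE|\le\frob E\le\sqrt{\eps R}\le\eta R$.
\item By \eqref{eq:gamma}, $K\Gamma=I_S(\tM-H)\Gamma$ has rank at most $s+g=O(\eta R)$. Hence $\nuc{K\Gamma}\le\sqrt{s+g}\,\frob K=O(\eta R)$.
\item Since $G=G(I-\Pi)$, \eqref{eq:angle} gives $|\ip G{K\Pi_T}|\le4\frob K\frob{\Pi_T(I-\Pi)}=O(\eta R)$.
\end{itemize}
As $h\le1$, we conclude that $\gamma\le g+\ip GN=O(\eta R)$. This is less than $R/4$ when $\eta$ is a small enough absolute constant.\qed

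\end{document}
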